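\documentclass[11pt]{article}

\usepackage[hmargin=1.1in,vmargin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{con}[lemma]{Conjecture}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\col}{\mathrm{col}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\def\bc{{\bf c}}
\def\bx{{\bf x}}
\def\by{{\bf y}}
\def\mE{\mathcal{E}}
\def\mG{\mathcal{G}}
\def\mL{\mathcal{L}}

\title{Matching the probabilistic lower bound on perfect hash families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For integers $b\ge k\ge 2$, a $b$-ary $k$-hash code, or perfect hash family, is a code over $[b]$ in which any $k$ codewords take $k$ different values at some coordinate. Let $R_{b,k}$ be the largest asymptotic rate of such codes. A random choice gives the classical lower bound $R_{b,k}\ge B_{b,k}$. Starting with K\"orner and Marton, and with Xing and Yuan, several papers have beaten this bound by small margins. The known upper bounds leave room for far more: a factor of order $\log k$ when $b=k^2$.

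In this paper we prove that the probabilistic bound has the right order of magnitude for \emph{every} $b\ge k^2$, that is, $R_{b,k}=\Theta(B_{b,k})$ with absolute constants. In particular, $\Theta(k\log N)$ functions are necessary and sufficient to hash all $k$-element subsets of a large $N$-element set into $k^2$ cells. If $b/k^2\to\infty$ and $b\le k^3/\ln^{36}k$, the probabilistic bound is asymptotically exact: $R_{b,k}=(1+o(1))B_{b,k}=(1+o(1))\frac1k\log_2(b/k^2)$.
\end{abstract}

\section{Introduction}
Random choice gives the best known constructions for many kinds of codes, and it is rarely known whether these constructions are close to optimal. Perfect hashing is a standard example. The probabilistic bound for this problem has been beaten several times, always narrowly. In this paper, we ask by how much it can be beaten, and we answer this question up to a constant factor whenever the alphabet size is at least the square of the number of keys.

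Let $b\ge k\ge2$ and $[b]=\{1,\dots,b\}$. A code $C\subseteq[b]^n$ is a $b$-ary \emph{$k$-hash code} if any $k$ distinct codewords have pairwise distinct symbols at some coordinate. The perfect $q$-hash codes studied by Xing and Yuan \cite{XY} form the case $b=k=q$.

The coordinates of such a code are $n$ functions from the universe $C$ to $[b]$, and each $k$-element subset is mapped injectively by one of them. The choice $b=k^2$, where a random function is injective on $k$ given keys with constant probability, is basic in applications. It underlies the dictionary of Fredman, Koml\'os and Szemer\'edi \cite{FKS}. The corresponding families are the $(N,k,k^2)$-splitters of Naor, Schulman and Srinivasan \cite{NSS}, used to derandomize color-coding \cite{AYZ}. Hash codes with $b>k$ are also the outer codes in the concatenation of K\"orner and Marton \cite{KM}.

Let $M(n,b,k)$ be the largest size of a $b$-ary $k$-hash code of length $n$. We study
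\[
R_{b,k}:=\limsup_{n\to\infty}\frac{\log_2M(n,b,k)}{n}.
\]
Write $p_m=\prod_{i=0}^{m-1}(1-i/b)$ for the probability that $m$ random symbols are distinct. The probabilistic lower bound \cite{FK,K86} is
\begin{equation}\label{eq:random}
R_{b,k}\ge B_{b,k}:=\frac1{k-1}\log_2\frac1{1-p_k}.
\end{equation}
For $b\ge k^2$ we have $\binom k2/(2b)\le 1-p_k\le\binom k2/b$, and hence
\begin{equation}\label{eq:Bsize}
\log_2\frac{2b}{k^2}\le(k-1)B_{b,k}\le\log_2\frac{8b}{k^2}.
\end{equation}
K\"orner and Marton \cite{KM} beat \eqref{eq:random} for $b=k=3$. Xing and Yuan \cite{XY} did so for all large $b=k$ and many small values, and Li and Shi \cite{LS} for all $b=k\ge3$. For large $k$ these gains are exponentially small compared with $B_{k,k}$. Very recently, Yuan and Zhu \cite{YZ} proved $R_{b,3}>B_{b,3}+1/250000$ for all $b\ge4$, and both they and Bhandari and Khetan \cite{BK} improved the lower bound on $R_{3,3}$.

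In the other direction, Fredman and Koml\'os \cite{FK} proved
\begin{equation}\label{eq:FK}
R_{b,k}\le p_{k-1}\log_2(b-k+2),
\end{equation}
and this was refined in \cite{KM,GR,CD,DCD}. For large alphabets a better bound is
\begin{equation}\label{eq:BW}
R_{b,k}\le\frac{\log_2b}{k-1},
\end{equation}
due to Bassalygo, Burmester, Dyachkov and Kabatianski \cite{BBDK} and to Blackburn and Wild \cite{BW}. It is asymptotic to $B_{b,k}$ when $\log b/\log k\to\infty$. For $b=k^2$ it exceeds $B_{b,k}$ by a factor of order $\log k$, and to our knowledge no bound of smaller order was known. A logarithmic gap of the same origin is a long-standing problem for cover-free families \cite{DR,Fur}.

To explain our technique, we first recall where \eqref{eq:BW} comes from. A codeword $\bx$ can be identified by revealing its symbols on $n/(k-1)$ suitable coordinates. Otherwise $k-1$ further codewords would collide with $\bx$ everywhere. Each revealed symbol carries $\log_2 b$ bits, and \eqref{eq:BW} follows.

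We identify $\bx$ by revealing \emph{other codewords}. We sample roughly $k$ of them, each forced to agree with $\bx$ on its own random set of roughly $n/k^2$ marked coordinates, and we keep the marks secret. There are still about $n/k$ marks in total. But since their positions are unknown, each mark carries only about $\log_2(b/k^2)$ bits about $\bx$. If many codewords remain plausible, then each of them collides with the sample on about $n/k$ coordinates. This contradicts the hash property, provided that different plausible codewords collide with the sample in different places. The main step is to prove this, by showing that the sample does not reveal where the marks lie. The argument is related to the Elias--Bassalygo bound \cite{Bas}, with the noisy observation made out of codewords, and to dependent random choice \cite{FS}. It also uses two standard tools, Fano's inequality and the truncated second moment of a likelihood ratio.

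Our main result is the following. All implied constants in this paper are absolute.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $b\ge k^2$. Then
\[
R_{b,k}=\Theta(B_{b,k})=\Theta\left(\frac1k\log_2\frac{2b}{k^2}\right).
\]
If moreover $b\le k^3/\ln^{36}k$, then
\[
k\,R_{b,k}=\log_2\frac{b}{k^2}+O\left(\log_2\log_2\frac{4b}{k^2}\right).
\]
In particular, $R_{b,k}=(1+o(1))B_{b,k}$ when $b/k^2\to\infty$ in this range.
\end{theorem}

Thus the smallest $(N,k,k^2)$-splitter has $\Theta(k\log N)$ members when $N$ is large in terms of $k$. For $b=\lfloor k^c\rfloor$ with fixed $2<c<3$, the rate is $(c-2+o(1))\frac{\log_2k}{k}$, whereas \eqref{eq:BW} gives the constant $c$. For smaller alphabets we obtain the following bound.

\begin{theorem}\label{thm:small}
For $2\le k\le b\le k^2$, one has
\[
R_{b,k}=O\left(\frac{k^2}{b-k+1}\,\min\left\{\log_2\frac{2k^2}{b},\ \log_2\frac{2b}{k}\right\}\right)\cdot B_{b,k}.
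\]
\end{theorem}

For $k\le b\le 2k$ this says $R_{b,k}=O(p_{k-1})$, which removes the logarithm from \eqref{eq:FK}. For $b=k$ it gives nothing new, and the gap of order $k^2$ in that case remains open. We expect the following.

\begin{con}
For all $b\ge k\ge 2$, one has $R_{b,k}=O(B_{b,k})$.
\end{con}

The rest of the paper is arranged as follows. In Section 2, we reduce hash codes to codes in which every set of codewords has few collisions. In Section 3, we bound the size of such codes by the sampling experiment described above. Section 4 deduces Theorem \ref{thm:main}, and Section 5 proves Theorem \ref{thm:small}.

\section{Hash codes and sparse codes}
\subsection{Hash codes}
We write $\bc(i)$ for the $i$th symbol of a word $\bc$. For $Z\subseteq[b]^n$, let $\col(Z)$ be the set of coordinates at which two distinct words of $Z$ agree, and put $s(Z)=n-|\col(Z)|$. A $k$-hash code is always assumed to have at least $k$ codewords. The hash property then says that $s(Z)\ge1$ for every set $Z$ of at most $k$ codewords.

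Let $C$ be a $k$-hash code and let $Z\subseteq C$ with $|Z|\le k-2$. Denote by $C_Z$ the restriction of $C\setminus Z$ to the coordinates outside $\col(Z)$. Applying the hash property to sets containing $Z$, we see that $C_Z$ is a $(k-|Z|)$-hash code of length $s(Z)$ and size $|C|-|Z|$.

\begin{lemma}[\cite{BBDK,BW}]\label{lm:BW}
One has $M(n,b,k)\le(k-1)b^{\lceil n/(k-1)\rceil}$.
\end{lemma}
\begin{proof}
Split $[n]$ into $k-1$ blocks of size at most $\lceil n/(k-1)\rceil$. If a codeword agreed on each block with some other codeword, we would get a set $Z$ of at most $k$ codewords with $s(Z)=0$. So each codeword is determined by its restriction to one of the blocks.
\end{proof}

\subsection{Sparse codes}
\begin{defn}
Let $\kappa>0$ be real. A code $C\subseteq[b]^n$ is $\kappa$-sparse if $|\col(Z)|\le|Z|\,n/\kappa$ for every $Z\subseteq C$.
\end{defn}

The next lemma passes from a hash code to a sparse code with almost no loss.

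\begin{lemma}\label{lm:reduction}
Let $C$ be a $k$-hash code of length $n$, and let $3/k\le\epsilon\le1$. There are a set $Z\subseteq C$ with $k':=k-|Z|\ge2$ and a real $\kappa\in[k'/2,k']$ such that
\begin{equation}\label{eq:reduction}
\frac{s(Z)}{\kappa}\le(1+\epsilon)\,\frac nk\,\min\left\{1,\frac{2k'}{\epsilon k}\right\},
\end{equation}
and such that $C_Z$ is $\kappa$-sparse if $k'\ge3$.
\end{lemma}
\begin{proof}
The function $\phi(z)=z^2/(z+\epsilon k)$ is convex for $z\ge0$, and
\[
\phi'(z)=1-\left(\frac{\epsilon k}{z+\epsilon k}\right)^2\le\min\left\{1,\frac{2z}{\epsilon k}\right\}.
\]
Among the sets of at most $k-2$ codewords, choose $Z$ to minimize $s(Z)/\phi(k-|Z|)$. Put
\[
\kappa=\frac{\phi(k')}{\phi'(k')}=\frac{k'(k'+\epsilon k)}{k'+2\epsilon k}\in[k'/2,k'].
\]
Comparison with the empty set gives $s(Z)/\phi(k')\le n/\phi(k)=(1+\epsilon)n/k$. Multiplying by $\phi'(k')$ gives \eqref{eq:reduction}.

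Let $k'\ge3$, and let $Z'\subseteq C\setminus Z$ have size $t$. If $t\le k'-2$, then minimality and convexity give
\[
s(Z\cup Z')\ge s(Z)\,\frac{\phi(k'-t)}{\phi(k')}\ge s(Z)\left(1-\frac t\kappa\right).
\]
Hence $|\col(Z')\setminus\col(Z)|\le t\,s(Z)/\kappa$. If $t\ge k'-1$, the same bound is trivial, because $(k'-2)(\epsilon k-1)\ge2$ is equivalent to $\kappa\le k'-1$.
\end{proof}

We will use two properties of sparse codes. The first says that all codewords with many collisions against a given set have their excess collisions in one small set of coordinates.

\begin{lemma}\label{lm:closure}
Let $C\subseteq[b]^n$ be $\kappa$-sparse and let $0<\epsilon\le1$. Every set $Y$ of at most $t$ codewords lies in a set $Z\subseteq C$ with $|Z|\le2t/\epsilon$ that has the following property. For each $\bc\in C\setminus Z$, there are at most $(1+\epsilon)n/\kappa$ coordinates outside $\col(Z)$ at which $\bc$ agrees with a word of $Z$.
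\end{lemma}
\begin{proof}
Start with $Z=Y$, and add a violating codeword to $Z$ as long as there is one. After $u$ additions, $u(1+\epsilon)n/\kappa\le|\col(Z)|\le(t+u)n/\kappa$. Thus $u\le t/\epsilon$.
\end{proof}

The second is a list recovery property for lists of size of order $\kappa^2$.

\begin{lemma}\label{lm:list}
Let $C\subseteq[b]^n$ be $\kappa$-sparse and let $0<\gamma\le1$. Let $\Sigma_1,\dots,\Sigma_n\subseteq[b]$ have size at most $L:=\gamma^3\kappa^2/100$. Then at most $\kappa^2$ codewords $\bc$ satisfy $\bc(i)\in\Sigma_i$ for $\gamma n$ or more coordinates $i$.
\end{lemma}
\begin{proof}
We may assume $L\ge1$. Put $N=\lceil2L/\gamma\rceil\le3\gamma^2\kappa^2/100$, and suppose that we can select $N$ such codewords. Let $h_i$ of them have their $i$th symbol in $\Sigma_i$. Among them we can form $m_i\ge(h_i-L)/2$ disjoint pairs that agree at $i$. We have $m_i\le N/2$ and $\sum_im_i\ge(\gamma N-L)n/2\ge\gamma Nn/4$.

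Form $Z$ by keeping each of the $N$ words independently with probability $N^{-1/2}$. Then $i\in\col(Z)$ with probability at least $1-(1-1/N)^{m_i}\ge3m_i/(4N)$. Hence $\E|\col(Z)|\ge3\gamma n/16$. Sparseness gives $\E|\col(Z)|\le\sqrt N\,n/\kappa\le\sqrt3\,\gamma n/10$, a contradiction.
\end{proof}

\subsection{A form of Fano's inequality}
Entropy $H$, mutual information $I$ and relative entropy $\KL$ are measured with natural logarithms. For distributions $P,Q$ on a finite set and any real function $f$, we have the variational inequality
\begin{equation}\label{eq:DV}
\KL(P\|Q)\ge\E_Pf-\ln\E_Qe^f .
\end{equation}
For a random word $\bx$ and a random variable $V$, write $p(\bc\mid V)=\PP[\bx=\bc\mid V]$. Thus $p(\bx\mid V)$ is the conditional probability of the value that $\bx$ actually takes.

\begin{lemma}\label{lm:fano}
Let $\bx,V,W$ take finitely many values, and let $\mL$ be a set of at most $L$ words determined by $(V,W)$. If $0<\delta L<1$, then
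\[
\PP\big[\bx\in\mL\text{ and }p(\bx\mid V)\le\delta\big]\le\frac{I(\bx;W\mid V)+1}{\ln(1/(\delta L))}.
\]
In particular, if $\bx$ is uniform on $M>L$ words and $\mL$ is determined by $W$, then $\PP[\bx\in\mL]\le(I(\bx;W)+1)/\ln(M/L)$.
\end{lemma}
\begin{proof}
Let $P$ be the law of $(\bx,V,W)$. Let $Q$ be the law with the same marginals on $(\bx,V)$ and $(V,W)$ under which $\bx$ and $W$ are independent given $V$. Then $\KL(P\|Q)=I(\bx;W\mid V)$, and the event $A$ in question has $Q(A)\le\delta L$. Apply \eqref{eq:DV} to $f=\one_A\ln(1/(\delta L))$, for which $\E_Qe^f\le2$.
\end{proof}

\section{An upper bound from hidden agreements}
This section proves the following bound on sparse codes.

\begin{theorem}\label{thm:sparse}
There are absolute constants $\kappa_0$ and $c_1\ge1$ and a function $M_0(b)$ with the following property. Let $\kappa\ge\kappa_0$ and $\kappa^2\le b\le\kappa^3/\ln^{29}\kappa$, and put $\ell=\ln(b/\kappa^2)$. Then every $\kappa$-sparse code $C\subseteq[b]^n$ of size $M\ge M_0(b)$ satisfies
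\[
\ln M\le\frac n\kappa\big(\ell+3\ln(\ell+2)+c_1\big).
\]
\end{theorem}

Throughout the section, $C$, $\kappa$ and $b$ are as in the theorem, and $\kappa_0$ is sufficiently large. We may assume that $\ln M\ge n/\kappa$. Put
\[
\gamma=(\ln\kappa)^{-4}.
\]
Here $o(1)$ denotes a quantity that tends to $0$ as $M\to\infty$ with $b$ fixed, uniformly in the other parameters. Note that $n\ge\log_bM$ also tends to infinity. We take $M_0(b)$ so large that every $o(1)$ term is at most $\gamma$ in absolute value.

\subsection{The experiment}
Fix $\alpha$ with $\kappa^{-2}\le\alpha\le\kappa^{-3/2}$. Choose $\bx$ uniformly from $C$. Then, independently for $l=1,2,\dots$, perform two steps.
\begin{itemize}
\item Choose a set $S_l\subseteq[n]$ of \emph{marks}, which contains each coordinate independently with probability $\alpha$.
\item Choose $\by_l$ uniformly among the codewords that agree with $\bx$ on $S_l$.
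\end{itemize}
Put $Y_t=(\by_1,\dots,\by_t)$ and $D=I(\bx;\by_1)$. Since the $\by_l$ are independent given $\bx$, we have $I(\bx;Y_t)\le tD$.

Given $S_1$, each of $\bx$ and $\by_1$ is uniform on $C$. So each of them separately is independent of $S_1$. Expanding $I(\bx;\by_1,S_1)$ by the chain rule in both orders gives
\begin{equation}\label{eq:identity}
D+I(S_1;\bx,\by_1)=I(\bx;\by_1\mid S_1)=H(\bx|_{S_1}\mid S_1)\le\alpha n\ln b .
\end{equation}
In particular,
\begin{equation}\label{eq:crude}
D\le3\kappa^{-1/2}\ln\kappa\cdot\ln M\le\gamma\ln M.
\end{equation}

Call a pair $(t,\epsilon)$ \emph{admissible} if $t$ is an integer with $1\le t\le\min\{\kappa,2/(\alpha\kappa)\}$, and $1/\ln\kappa\le\epsilon\le1/2$. For such a pair, let $Z_t$ be the set given by Lemma \ref{lm:closure}, chosen as a function of the unordered set $\{\by_1,\dots,\by_t\}$. Put $K_t=\col(Z_t)$. By sparseness,
\begin{equation}\label{eq:Ksize}
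|K_t|\le\frac{2t}{\epsilon\kappa}\,n .
\end{equation}
Let $\mG_t$ be the event that $p(\bx\mid Y_t)\le M^{-\epsilon}$. It expresses that the sample has failed to identify $\bx$. When $\mG_t$ fails, $\bx$ lies in a set of at most $M^\epsilon$ words determined by $Y_t$. Using Lemma \ref{lm:fano} for the first inequality, we get
\begin{equation}\label{eq:G}
1-\PP[\mG_t]\le\frac{tD+1}{(1-\epsilon)\ln M},\qquad
\PP[\mG_t,\ \bx\in Z_t]\le\frac{2t}{\epsilon}M^{-\epsilon}=o(1).
\end{equation}

To study a typical mark, adjoin to the experiment an independent uniform coordinate $i\in[n]$, and let $\PP^*$ be the probability conditioned on $i\in S_1$. The coordinate $i$ remains uniform under $\PP^*$. If an event $A$ does not involve $i$, then
\begin{equation}\label{eq:star}
\PP^*[A]=\frac{\E\big[|S_1|\,\one_A\big]}{\alpha n}=\PP[A]+o(1),
\end{equation}
because $|S_1|$ has mean $\alpha n$ and variance at most $\alpha n$.

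\subsection{The marks stay hidden}
The set $K_t$ is computed from the sample, so it could be strongly correlated with the marks. The next lemma shows that, as long as $\bx$ is not identified, $K_t$ catches little more than a random set of the same size would.

\begin{lemma}\label{lm:hidden}
For every admissible pair $(t,\epsilon)$, one has
\[
\PP^*[\mG_t,\ i\in K_t]\le\frac{4t}{\epsilon\kappa}+O(\gamma/\epsilon).
\]
\end{lemma}
\begin{proof}
We will hide the mark among the first $g=\lceil\gamma t/\ln\kappa\rceil$ samples. Note that $g\alpha\le t\alpha\le2/\kappa$. Put
\[
W=(S_l,\bx|_{S_l})_{l\le g},\qquad V=(\by_{g+1},\dots,\by_t),\qquad U=(W,V).
\]
Let $\mG'$ be the event that $p(\bx\mid V)\le M^{-\epsilon/2}$. When it fails, $\bx$ lies in a set of at most $M^{\epsilon/2}$ words determined by $Y_t$. Hence $\PP[\mG_t\setminus\mG']\le M^{-\epsilon/2}$. By \eqref{eq:star}, it suffices to prove the lemma with $\mG'$ in place of $\mG_t$.

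\medskip\noindent{\it Step 1: a typical symbol of $\bx$ is hard to predict from $U$.}
For each $i\in[n]$, let
\[
\Sigma_i=\left\{a\in[b]:\ \PP[\bx(i)=a\mid U]\ge\frac{100}{\gamma^3\kappa^2}\right\},\qquad
\delta_i=\PP[\mG',\ \bx(i)\in\Sigma_i].
\]
Then $|\Sigma_i|\le\gamma^3\kappa^2/100$. Let $\mL$ be the set of codewords that lie in these lists at $\gamma n$ or more coordinates. It is determined by $U$, and $|\mL|\le\kappa^2$ by Lemma \ref{lm:list}. As $S_1,\dots,S_g$ are independent of $(\bx,V)$,
\[
I(\bx;W\mid V)\le g\alpha n\ln b\le\left(\frac{2\gamma}{\kappa\ln\kappa}+\kappa^{-3/2}\right)3n\ln\kappa=O(\gamma)\ln M.
\]
Lemma \ref{lm:fano} with $\delta=M^{-\epsilon/2}$ gives $\PP[\mG',\ \bx\in\mL]=O(\gamma/\epsilon)$. Therefore
\begin{equation}\label{eq:delta}
\frac1n\sum_{i=1}^n\delta_i\le\gamma+\PP[\mG',\ \bx\in\mL]=O(\gamma/\epsilon).
\end{equation}

\medskip\noindent{\it Step 2: the likelihood ratio of one mark.}
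Fix $i\in[n]$. Let $Q_0$ be the law of the experiment given that $i$ lies in none of $S_1,\dots,S_g$. This condition has probability at least $1-g\alpha\ge1/2$, so $Q_0\le2\PP$. For $1\le l\le g$, let $Q_l$ be the law given that $i$ lies in $S_l$ and in no other set among $S_1,\dots,S_g$.

Let $U^-$ be defined as $U$ is, with $S_l\setminus\{i\}$ in place of $S_l$ for each $l\le g$. The pair $(\bx,U^-)$ is independent of the events $i\in S_l$, $l\le g$. So it has the same law under $\PP,Q_0,\dots,Q_g$. Put $\rho(a)=\PP[\bx(i)=a\mid U^-]$. Under $Q_0$ we have $U^-=U$ and $\rho(a)=\PP[\bx(i)=a\mid U]$.

Let $C_l$ be the set of codewords that agree with $\bx$ on $S_l\setminus\{i\}$, and let $\sigma_l(a)$ be the fraction of words of $C_l$ with $i$th symbol $a$. Both are determined by $U^-$. Since $\bx\in C_l$, we have $\sigma_l(a)>0$ whenever $\rho(a)>0$.

Condition on $U^-$. Under $Q_0$, the words $\by_1,\dots,\by_g$ are independent and uniform on $C_1,\dots,C_g$. Under $Q_l$, they are still independent and only the law of $\by_l$ changes. Its $i$th symbol now has law $\rho$, and given that symbol it is uniform among the matching words of $C_l$. Thus the law of $(U^-,\by_1,\dots,\by_g)$ under $Q_l$ has density
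\[
\Lambda_l=\frac{\rho(\by_l(i))}{\sigma_l(\by_l(i))}
\]
with respect to its law under $Q_0$.

\medskip\noindent{\it Step 3: large ratios are rare.}
Put $\theta=100b/(\gam…)$\footnotemark[0]\!\!
\end{proof}
\end{document}
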